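\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=magenta,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
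\newcommand{\Fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\FM}{\mathrm{FM}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{On the $p$-adic variational Hodge conjecture for formal schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $p$-adic variational Hodge conjecture of Fontaine and Messing predicts that a cycle class on the special fiber of a smooth projective scheme over $W(k)$ lifts as soon as it lies in the Hodge filtration. We decide whether this holds for smooth proper formal schemes with projective special fiber. For cycles of codimension $r$ in relative dimension $d$, it holds for $r=0,1,d$, and it fails in all other cases, over $\ZZ_p$ and for every prime $p$. In the basic example, for $p\geq 11$, a $K_0$-class lifts compatibly to all infinitesimal thickenings, while no multiple of its Chern character comes from the formal scheme. The same example gives a smooth proper rigid threefold without the resolution property. We also give a counterexample among formal abelian schemes.

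The proofs combine Grothendieck--Messing theory with positivity on the special fiber.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$, let $W=W(k)$, and let $X$ be a smooth projective scheme over $W$ with reductions $X_n=X\otimes W/p^n$. A cycle of codimension $r$ on $X_1$ has a class in crystalline cohomology, which is also the de Rham cohomology of $X$. Fontaine and Messing conjectured that a multiple of this class comes from $X$ whenever it lies in the $r$-th step of the Hodge filtration. This is the $p$-adic variational Hodge conjecture; see \cite[Conjecture 1.2]{BEK14} and \cite[Conjecture 1.3]{AMMN22}. For divisors it is a theorem of Berthelot and Ogus \cite{BeO83}, who lift a power of the line bundle to all the $X_n$ and then apply Grothendieck's existence theorem.

Bloch, Esnault, and Kerz \cite{BEK14} proposed to treat higher codimension along the same lines, by studying separately the two maps
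\[
K_0(X)\longrightarrow \varprojlim_n K_0(X_n)\longrightarrow K_0(X_1).
\]
The second map is now well understood. A rational class lifts through it exactly when its Chern character lies in the Hodge filtration. This was proved in \cite{BEK14} for large $p$, and by Antieau, Mathew, Morrow, and Nikolaus \cite[Theorem D]{AMMN22} in general, after work of Beilinson \cite{Bei14}. What remains is the \emph{algebraization problem}: to replace a compatible system of classes by a class on $X$ having the same Chern character on $X_1$. No general method is known for this step.

By the existence theorem, coherent sheaves on $X$ are the same as coherent sheaves on its formal completion. So both the conjecture and the algebraization problem make sense for any smooth proper formal scheme with projective special fiber, and the proof for divisors works in that generality. One may therefore hope for an existence theorem for $K$-theory classes on such formal schemes, which would imply the conjecture. In this paper we show that there is no such theorem, and we determine exactly in which dimensions and codimensions the formal version of the conjecture holds.

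\subsection{Main results}

Let $\fX$ be a smooth proper $p$-adic formal scheme over $W$ with projective special fiber $X_1$. Let $K_0(\fX)$ be the Grothendieck group of coherent sheaves on $\fX$. For $\xi\in K_0(\fX)_\QQ$, we write $\ch_r(\xi)\in\CH^r(X_1)_\QQ$ for the Chern character of its derived restriction to $X_1$.

\begin{definition}
We say that $\fX$ \emph{satisfies $\FM_r$} if, for every $z\in\CH^r(X_1)_\QQ$ whose crystalline class $\cl(z)$ lies in $F^rH^{2r}_{\dR}(\fX/W)[1/p]$, there is $\xi\in K_0(\fX)_\QQ$ with $\cl(\ch_r(\xi))=\cl(z)$.
\end{definition}

\begin{theorem}[= Proposition \ref{prop:easy} and Theorem \ref{thm:all}]\label{thm:main-intro}
Let $p$ be any prime and let $0\leq r\leq d$.
\begin{enumerate}[(i)]
\item If $r\in\{0,1,d\}$, then every smooth proper formal scheme over $W$ of relative dimension $d$ with projective special fiber satisfies $\FM_r$.
\item If $2\leq r\leq d-1$, then there is such a formal scheme over $\ZZ_p$ which does not satisfy $\FM_r$. The failure persists modulo numerical equivalence, and after base change to any discrete valuation ring finite over $\ZZ_p$ or over $W(\Fpbar)$.
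\end{enumerate}
\end{theorem}

The first case of (ii) is $(d,r)=(3,2)$, and the others follow from it. Here the example is explicit up to the choice of a parameter.

\begin{theorem}[= Theorem \ref{thm:threefold}]\label{thm:threefold-intro}
Let $k=\Fpbar$. There are a plane quartic $C$ with a point $o$, an elliptic curve $E$, and a principal $E$-bundle $\fX$ over the formal completion of $C\times C$, all defined over $\ZZ_p$, with special fiber $C_1\times C_1\times E_1$, such that the following holds. Let $\Delta$ be the diagonal of $C\times C$, and put
\[
z=2[C\times o\times 0]+2[o\times C\times 0]-[\Delta\times 0]\in\CH^2(X_1).
\]
Let $\xi_1\in K_0(X_1)$ be the corresponding combination of structure sheaves.
\begin{enumerate}[(i)]
\item The class $\cl(z)$ lies in $F^2H^4_{\dR}(\fX/W)[1/p]$.
\item If $p$ is odd, $\xi_1$ lifts to $K_0(X_n)$ for every $n$. If $p\geq11$, it lifts to $\varprojlim_nK_0(X_n)$.
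\item There is no $\xi\in K_0(\fX)_\QQ$ such that $\ch_2(\xi)$ is numerically equivalent to $z$.
\end{enumerate}
\end{theorem}

The failure also occurs for abelian schemes, with a class that is a polynomial in divisor classes on the special fiber.

\begin{theorem}[= Theorem \ref{thm:weil}]\label{thm:weil-intro}
For every $p$ there is a formal abelian scheme $\fA$ of relative dimension $4$ over $\ZZ_p$ with the following properties. Its special fiber is a power of an ordinary elliptic curve, and carries a cycle $z$ of codimension $2$ with $\cl(z)\in F^2$ and $z^2\neq0$. For every coherent sheaf $\cF$ on $\fA\otimes W(\Fpbar)$, the classes $\ch_1(\cF)$ and $\ch_2(\cF)$ are numerically trivial.
\end{theorem}

Our description of the sheaves on the threefold has a consequence in rigid geometry.

\begin{theorem}[= Theorem \ref{thm:resolution}]\label{thm:resolution-intro}
Every vector bundle on the rigid generic fiber of the threefold of Theorem \ref{thm:threefold-intro} has Euler characteristic $0$. In particular, some coherent sheaf on this smooth proper rigid space is not a quotient of a vector bundle.
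\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item Our formal schemes are not algebraizable. We do \emph{not} disprove the conjecture of Fontaine and Messing, which concerns schemes and remains open. The results show that a proof has to use the algebraicity of $X$ beyond the projectivity of all the $X_n$.
\item It is pointed out in \cite[\S1]{BEK14} that one may have to move a compatible system of classes before it can be algebraized. In Theorem \ref{thm:threefold-intro}, no such move helps.
\item The examples can be chosen congruent to a projective scheme modulo any given power of $p$. So the failure cannot be detected on any fixed infinitesimal thickening.
\end{enumerate}
\end{remark}

\subsection{Comparison with the work of Voisin}

The closest earlier result is complex analytic. Voisin \cite{Voi02} showed that on a very general four-dimensional complex torus of Weil type, every coherent sheaf has $c_2=0$, although there are nonzero Hodge classes of degree $4$. She also showed that locally free resolutions need not exist there. Theorem \ref{thm:weil-intro} is a $p$-adic counterpart of her theorem, and we owe to her the choice of tori and the use of Bogomolov's inequality. Her proof rests on Hermite--Einstein metrics. We use instead Langton's algorithm \cite{Lgt75} and Langer's theorems \cite{Lan04}, \cite{Lan11} in characteristic $p$.

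That a projective special fiber can play the part of a K\"ahler class, through Langton's algorithm, is an idea of Li \cite{Li20}. Petrov \cite{Pet21} used non-algebraizable formal abelian schemes to violate Hodge symmetry. In equal characteristic zero, \cite{BEK14b} shows that an individual compatible system of $K_0$-classes on a projective scheme need not be algebraizable. Theorem \ref{thm:threefold-intro} is of a different nature, since it rules out every class with the given Chern character. We are not aware of an earlier counterexample to $\FM_r$.

\subsection{The mechanism in dimension three}

Let $S=C\times C$ and let $J$ be the Jacobian of $C$. We pull back a very general formal extension of $J$ by $E$ along the sum map $S\to J$, and obtain $\pi:\fX\to\widehat S$. In $J\times J$, the divisor $D=\pi_*z$ becomes homologous to the curve $\{(x,-x)\}$. The extension splits over this curve, and this is why $z$ is a Hodge class. But the curve does not lie on $S$.

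Now let $\cF$ be a coherent sheaf on $\fX$. The Hodge condition forces $\pi_*\ch_2(\cF)$ to have degree zero with respect to an ample class on $S$. It also forces $\cF$ to be semistable of degree zero on the generic fiber of $\pi$. After a twist by a torsion line bundle, $\cF$ then has no cohomology on that fiber, so $-\pi_*\ch_2(\cF)$ is effective, apart from a contribution of torsion sheaves that is handled separately. An effective class of degree zero vanishes, whereas $D$ does not. The effective divisor used here is a slice of the spectral cover of Friedman, Morgan, and Witten \cite{FMW99}. Its effectivity is a relative form of the inequality of B\u{a}nic\u{a} and Le Potier \cite{BaL87} on non-algebraic complex surfaces.

\subsection{Further problems}

\begin{enumerate}[(i)]
\item We expect Theorem \ref{thm:threefold-intro}(ii) to hold for all primes. The restrictions come from the two results quoted in \S\ref{sec:lifting}.
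\item Morrow \cite{Mor19} proved a deformation theorem for $K_0$-classes over $k[[t]]$. It would be interesting to know whether our examples have analogues in that setting.
\item Which Hodge classes on a formal abelian scheme come from coherent sheaves? We only treat very general members of one family.
\end{enumerate}

\subsection{Organization of the paper}

In \S\ref{sec:prelim} we collect general facts and prove Theorem \ref{thm:main-intro}(i). In \S\ref{sec:construction} we construct the threefold and check the Hodge condition. In \S\ref{sec:lifting} we lift the class to all infinitesimal thickenings, and in \S\ref{sec:sheaves} we show that it does not come from the formal scheme. The abelian example is the subject of \S\ref{sec:weil}. In \S\ref{sec:consequences} we deduce Theorems \ref{thm:main-intro}(ii) and \ref{thm:resolution-intro}.

\subsection{Notations and conventions}

\begin{enumerate}[(i)]
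\item We put $W_n=W/p^n$ and $K=W[1/p]$. From \S\ref{sec:construction} on, $k=\Fpbar$. Objects defined over $\ZZ_p$ keep their names after base change to $W$.
\item Formal schemes are $p$-adic, and special fibers are geometrically connected. A hat denotes $p$-adic completion, and a subscript $n$ on a scheme denotes reduction modulo $p^n$.
\item We identify $H^*_{\dR}(\fX/W)$ with the crystalline cohomology of $X_1$. We write $F^r$ for the image of $\mathbb H^*(\fX,\Omega^{\geq r})$, and also for its $K$-span. This filtration is multiplicative and functorial. Cycle classes are those of \cite{GiM87}, and $\equiv$ denotes numerical equivalence.
\item A property holds for \emph{very general} $\lambda\in p^2\ZZ_p^N$ if it holds outside the zero sets of countably many nonzero polynomials with coefficients in $K$. By Baire's theorem, such $\lambda$ are dense.
\item We use without further reference the finiteness, comparison, and existence theorems for proper morphisms of noetherian formal schemes \cite[\S\S3.4, 4.1, 5.1, 5.4]{EGA3}.
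\end{enumerate}

\section{Coherent sheaves and Hodge classes on formal schemes}\label{sec:prelim}

In this section $\fX$ is a smooth proper formal scheme over $W$ of relative dimension $d$ with projective special fiber.

\subsection{Specialization}

The formal scheme $\fX$ is regular, so coherent sheaves on it are perfect complexes. Derived restriction gives maps $K_0(\fX)\to K_0(X_n)$. For $n=1$ this is
\[
\spc:K_0(\fX)\longrightarrow K_0(X_1),\qquad [\cF]\longmapsto[\cF/p\cF]-[\cF[p]].
\]
The map $\spc$ kills the sheaves annihilated by a power of $p$. It commutes with derived direct images and with tensoring by line bundles. By definition, $\ch_r(\cF)=\ch_r(\spc\cF)$.

\begin{lemma}\label{lem:necessary}
For every coherent sheaf $\cF$ on $\fX$ and every $r$, we have $\cl(\ch_r(\cF))\in F^r$.
\end{lemma}

\begin{proof}
The obstructions to lifting a line bundle from $X_n$ to $X_{n+1}$ are killed by $p$. So a power of an ample line bundle lifts to $X_n$, and $X_n$ is projective. Hence $\spc\cF$ is the restriction of a virtual vector bundle on $X_n$. The crystalline Chern classes of the reduction of a vector bundle on $X_n$, taken in $H^*_{\dR}(X_n/W_n)$, are its de Rham Chern classes \cite{BeI70}. It follows that $c_r(\spc\cF)$ maps to zero in $\mathbb H^{2r}(X_n,\Omega^{<r})$ for all $n$. These groups have finite length, so their limit is $\mathbb H^{2r}(\fX,\Omega^{<r})$. Thus $c_r(\spc\cF)\in F^r$ for all $r$, and the lemma follows by multiplicativity.
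\end{proof}

Over a ramified base, $\spc$ is defined in the same way with a uniformizer in place of $p$. This gives nothing new.

\begin{lemma}\label{lem:ramified}
Let $\fX$ be defined over $\ZZ_p$, let $W=W(\Fpbar)$, and let $V$ be a discrete valuation ring finite over $\ZZ_p$ or over $W$. Then the image of $K_0(\fX_V)_\QQ$ in $K_0(X_1\otimes\Fpbar)_\QQ$ is contained in the image of $K_0(\fX_W)_\QQ$.
\end{lemma}

\begin{proof}
After an unramified extension we may assume that $V$ is finite over $W$, of degree $e$, with uniformizer $\varpi$. Let $\cF$ be a coherent sheaf on $\fX_V$ without $p$-torsion. Then $\cF/p\cF$ has a filtration with $e$ quotients isomorphic to $\cF/\varpi\cF$. So the direct image of $\cF$ on $\fX_W$ specializes to $e\cdot\spc\cF$.
\end{proof}

\begin{proposition}\label{prop:easy}
The formal scheme $\fX$ satisfies $\FM_r$ for $r=0,1,d$.
\end{proposition}

\begin{proof}
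The case $r=0$ is trivial. For $r=d$, every closed point of $X_1$ lifts by smoothness to a closed subscheme of $\fX$ which is finite \'etale over $W$.

The case $r=1$ is \cite[Theorem 3.8]{BeO83}, whose argument only involves the formal scheme. We recall it. Let $L$ be a line bundle on $X_1$ with $c_1(L)\in F^1$ rationally. Then $L^p$ lifts to $X_2$. The obstruction to lifting it further to $\fX$ lies in $H^2(\fX,1+p^2\cO)$, which the logarithm identifies with $H^2(\fX,p^2\cO)$. Its image in $H^2(\fX,\cO)$ is, up to sign, the image of the crystalline class $c_1(L^p)$. So the obstruction is torsion, and a power of $L$ lifts to $\fX$.
\end{proof}

\subsection{Formal abelian schemes}

We use the theorems of Serre--Tate and Grothendieck--Messing in the following form. We work modulo $p^2$ so that the divided powers are nilpotent also for $p=2$.

\begin{theorem}[{\cite[Chapter V]{Mes72}}]\label{thm:GM}
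Let $A$ be an abelian scheme over $\ZZ_p$, let $M=H^1_{\dR}(A/\ZZ_p)$, and let $F\subset M$ be the Hodge filtration. Formal abelian schemes over $\ZZ_p$ lifting $A_2$ correspond bijectively, through their Hodge filtrations, to direct summands of $M$ congruent to $F$ modulo $p^2$. A homomorphism modulo $p^2$ lifts if and only if it respects the Hodge filtrations, and the lift is unique.
\end{theorem}

The de Rham cohomology of such a lift is $\bigwedge^*M$, with the filtration induced by that of $M$. Its Hodge--de Rham spectral sequence degenerates.

\section{A principal elliptic bundle over a product of curves}\label{sec:construction}

\subsection{The construction}

Let $C\subset\mathbb P^2_{\ZZ_p}$ be the curve $x^3y+y^3z+z^3x=0$ if $p\neq7$, and the curve $x^4+y^4=z^4$ if $p=7$. It is smooth over $\ZZ_p$ and has a section $o$. Let $j:C\to J$ be the embedding in its Jacobian with $j(o)=0$. Put
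\[
S=C\times C,\qquad s:S\to J,\quad s(x,y)=j(x)+j(y).
\]
The fibers of $C$ are not hyperelliptic, so $s$ is finite. We fix an ample line bundle $\Theta$ on $J$. Then $\theta=s^*\Theta$ is ample on $S$. Consider the divisor
\[
D=2(C\times o)+2(o\times C)-\Delta .
\]
Since $D\cdot(C\times o)=1$, it is not numerically trivial.

\begin{construction}\label{cons:X}
Let $E$ be any elliptic curve over $\ZZ_p$. Write $H^1_{\dR}(J\times E)=M_J\oplus M_E$, with Hodge filtration $F_J\oplus\ZZ_p\omega$. For $\lambda\in p^2M_J$, put
\[
F_\lambda=F_J\oplus\ZZ_p(\omega+\lambda).
\]
Let $\fT$ be the formal abelian scheme attached to $F_\lambda$ by Theorem \ref{thm:GM}. The inclusion of $E$ and the projection to $J$ respect the filtrations. So they lift to a complex
\[
0\longrightarrow\widehat E\longrightarrow\fT\longrightarrow\widehat J\longrightarrow0 .
\]
Its terms are flat over $\ZZ_p$, and modulo $p$ it is the split sequence. Hence $\fT\to\widehat J$ is smooth with kernel $\widehat E$. We define
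\[
\fX=\widehat S\times_{\widehat J}\fT,\qquad \pi:\fX\to\widehat S,\qquad t:\fX\to\fT .
\]
This is a principal $\widehat E$-bundle over $\widehat S$. Its special fiber is $Y=X_1=S_1\times E_1$, and the maps $\pi$ and $t$ on $Y$ do not depend on $\lambda$. The cycle $z$ of Theorem \ref{thm:threefold-intro} is
\begin{equation}\label{eq:z}
z=\pi^*D\cdot t^*(J_1\times0),\qquad\text{and}\qquad\pi_*z=D .
\end{equation}
\end{construction}

We also need the formal abelian scheme $\fT'=(\widehat J\times\widehat J)\times_{\widehat J}\fT$, formed with the addition of $J$. It has a projection $t':\fT'\to\fT$, and $j\times j$ induces a map $a:\fX\to\fT'$ with $t'a=t$. The special fiber of $\fT'$ is $J_1\times J_1\times E_1$.

\subsection{The Hodge condition}

The results of this subsection and of \S\ref{sec:lifting} hold for every $\lambda$.

\begin{lemma}\label{lem:duality}
The natural map $H^3(\fX,\Omega^3)\to H^6_{\dR}(\fX/W)$ is an isomorphism. A class in $H^3(\fX,\Omega^1)$ is zero if its product with $a^*\omega'$ is zero for all $\omega'\in H^0(\fT',\Omega^2)$.
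\end{lemma}

\begin{proof}
As $\dim Y=3$, we have $H^3(\fX,\Omega^i)\otimes k=H^3(Y,\Omega^i)$. So $H^3(\fX,\Omega^3)$ is cyclic. It surjects onto $H^6_{\dR}(\fX/W)\cong W$, and the first assertion follows.

By the K\"unneth formula, the $2$-forms on $Y$ are spanned by products of $1$-forms, and these come from $J_1\times J_1\times E_1$. So we can choose $\omega'_1,\dots,\omega'_\nu\in H^0(\fT',\Omega^2)$ whose pullbacks form a basis of $H^0(Y,\Omega^2)$. Multiplication by them gives a map
\[
H^3(\fX,\Omega^1)\longrightarrow H^3(\fX,\Omega^3)^{\oplus\nu}\cong W^{\oplus\nu},
\]
which is bijective modulo $p$ by Serre duality. By Nakayama's lemma it is surjective, and its source is generated by $\nu$ elements. So it is bijective.
\end{proof}

Let $c\in H^1(\fX,\Omega^1)$ be the Hodge Chern class of the line bundle $\pi^*\cO(D)$.

\begin{proposition}\label{prop:vanishing}
For every $b\in H^2(\fT,\cO)$, we have $c\cup t^*b=0$ in $H^3(\fX,\Omega^1)$.
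\end{proposition}

\begin{proof}
Lift $b$ to $\tilde b\in H^2_{\dR}(\fT/W)$. Let $\omega'\in H^0(\fT',\Omega^2)$. This form is closed, so we can put
\[
u=t'^*\tilde b\cup\omega'\in H^4_{\dR}(\fT'/W).
\]
The image of $c\cup t^*b\cup a^*\omega'$ in $H^6_{\dR}(\fX/W)$ is $\cl(D\times E_1)\cup a^*u$. By Lemma \ref{lem:duality}, it suffices to show that this class has degree zero. We compute the degree on the special fiber.

For integers $m,n$, consider the map
\[
f_{m,n}:C_1\times E_1\to J_1\times J_1\times E_1,\qquad(x,e)\mapsto(m\,j(x),\,n\,j(x),\,e),
\]
and put $q(m,n)=\int f_{m,n}^*u$. The degree in question is $2q(1,0)+2q(0,1)-q(1,1)$. Only the component of $u$ in $\bigwedge^2(M_J\oplus M_J)\otimes\bigwedge^2M_E$ contributes to $q$, and $f_{m,n}^*$ is linear in $(m,n)$ on $M_J\oplus M_J$. So $q$ is a quadratic form, and the parallelogram law gives
\[
2q(1,0)+2q(0,1)-q(1,1)=q(1,-1).
\]

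The map $f_{1,-1}$ lifts to a morphism $f:\widehat C\times\widehat E\to\fT'$ given by the same formula, because $j(x)-j(x)=0$ and $\widehat E$ is the kernel of $\fT\to\widehat J$. The composite $t'f$ factors through $\widehat E$, and all of $H^2_{\dR}(E)$ lies in $F^1$. Hence $f^*t'^*\tilde b\in F^1$, and $f^*u\in F^3H^4_{\dR}(C\times E)=0$. Thus $q(1,-1)=0$.
\end{proof}

\begin{corollary}\label{cor:hodge}
We have $\cl(z)\in F^2H^4_{\dR}(\fX/W)$.
\end{corollary}

\begin{proof}
Let $\tilde b\in H^2_{\dR}(\fT/W)$ be the crystalline class of $J_1\times0$, with image $b$ in $H^2(\fT,\cO)$. By \eqref{eq:z}, $\cl(z)=c_1(\pi^*\cO(D))\cup t^*\tilde b$. The first factor lifts to $\mathbb H^2(\fX,\Omega^{\geq1})$. So $\cl(z)$ lifts to a class in $\mathbb H^4(\fX,\Omega^{\geq1})$ whose image in $H^3(\fX,\Omega^1)$ is $c\cup t^*b=0$. This class comes from $\mathbb H^4(\fX,\Omega^{\geq2})$.
\end{proof}

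\section{Infinitesimal lifts in \texorpdfstring{$K$}{K}-theory}\label{sec:lifting}

The deformation theorems recalled in the introduction are stated for schemes and with rational coefficients. So we construct the lifts directly. We need two known results. The first is the exponential map on $K_2$, which goes back to Kurihara \cite{Kur98}.

\begin{theorem}[{\cite[(12.1) and Theorem 12.3]{BEK14}}]\label{thm:exp}
Let $p$ be odd, and let $R$ be a local ring of a smooth $W_n$-scheme. There is a homomorphism
\[
\Exp:p\,\Omega^1_{R/W_n}\longrightarrow K_2(R),\qquad pg\dlog u\longmapsto\{\exp(pg),u\}\quad(g\in R,\ u\in R^\times).
\]
\end{theorem}

The forms $g\dlog u$ generate $\Omega^1_{R/W_n}$. So $\Exp$ defines a map of Zariski sheaves $p\,\Omega^1_{X_n}\to\cK_{2,X_n}$, whose image dies in $\cK_{2,Y}$. The second result is Hu's computation of relative $K$-groups, which requires no projectivity.

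\begin{theorem}[{\cite[Corollary 10.5(i)]{Hu25}}]\label{thm:Hu}
Let $\fX$ be a smooth separated formal scheme of finite type over $W$, of relative dimension $d\leq p-5$. There are isomorphisms, compatible with $n$,
\[
K_0(X_n,X_1)\cong\bigoplus_{r=1}^{p-1}\mathbb H^{2r-1}(X_1,P_{r,n}^\bullet),
\]
where $P_{r,n}^\bullet$ is the de Rham complex with terms $p^{r-i}\Omega^i_\fX/p^{(r-i)n}\Omega^i_\fX$ in degrees $0\leq i<r$.
\end{theorem}

We return to the threefold of Construction \ref{cons:X}.

\begin{proposition}\label{prop:lifts}
If $p$ is odd, then $\xi_1$ lifts to $K_0(X_n)$ for every $n$. If $p\geq11$, then it lifts to $\varprojlim_nK_0(X_n)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: $z$ lifts to $H^2(Y,\cK_{2,X_n})$.}
Represent the line bundle $\cO(J_1\times0)$ by a \v Cech cocycle on an affine covering of $J_1\times E_1$, and lift it to a cochain $m$ of units on $\fT$. Then $\partial m=\exp(pb)$ for a $2$-cocycle $b$ with values in $\cO_\fT$. Pull back $m$ and $b$ to $\fX$. Refine the covering to an affine covering on which $\pi^*\cO(D)$ is given by a cocycle $l$. By Proposition \ref{prop:vanishing}, there is a $2$-cochain $\vartheta$ with values in $\Omega^1_\fX$ such that $b\cup\dlog l=\partial\vartheta$.

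Let $\{m,l\}$ be the $2$-cochain $\{m_{\alpha\beta},l_{\beta\gamma}\}$ with values in $\cK_{2,X_n}$. We have
\[
\partial\{m,l\}=\{\partial m,l\}=\Exp(p\,b\cup\dlog l)=\partial\Exp(p\vartheta).
\]
So $\{m,l\}-\Exp(p\vartheta)$ is a cocycle. Its restriction to $Y$ is the product of the classes of the two line bundles. Under Bloch's formula $H^2(Y,\cK_2)=\CH^2(Y)$, this product is $\pm z$, by \eqref{eq:z} and \cite{Gra78}.

\textbf{Step 2: $\xi_1$ lifts to $K_0(X_n)$.}
Consider the Zariski descent spectral sequence \cite[Theorem 10.3]{ThT90}
\[
H^i(Y,\cK_{q,X_n})\Longrightarrow K_{q-i}(X_n).
\]
All differentials vanish on $H^2(Y,\cK_{2,X_n})$, since $\dim Y=3$. So the lift of $z$ is the leading term of an element $\xi_n$ in the second step of the filtration on $K_0(X_n)$. On the regular scheme $Y$, this spectral sequence agrees with the coniveau spectral sequence \cite{GiS99}. Hence, after a change of sign if necessary, $\xi_n|_Y-\xi_1$ is the class of a zero-cycle. Closed points lift to sections of $X_n$, so $\xi_1$ lifts.

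\textbf{Step 3: compatibility.}
The lifts of $\xi_1$ to $K_0(X_n)$ form a torsor under the image $G_n$ of $K_0(X_n,Y)$. Let $p\geq11$. By Theorem \ref{thm:Hu}, the groups $K_0(X_n,Y)$ form an inverse system of $W$-modules of finite length. This system and its quotient $(G_n)$ satisfy the Mittag-Leffler condition. So $\varprojlim^1G_n=0$, and the torsors have a compatible system of points.
\end{proof}

\section{Coherent sheaves on the elliptic bundle}\label{sec:sheaves}

In this section $\fX$ is as in Construction \ref{cons:X}, with $\lambda$ very general.

\subsection{A numerical constraint}

\begin{lemma}\label{lem:general}
For very general $\lambda$, every $\gamma\in\CH^2(Y)_\QQ$ with $\cl(\gamma)\in F^2$ satisfies $\theta\cdot\pi_*\gamma=0$.
\end{lemma}

\begin{proof}
For $\gamma\in\CH^2(Y)_\QQ$, consider the bilinear form
\[
B_\gamma(u,v)=\int_Y\cl(\gamma)\cup t^*(u\cup v)\qquad\text{on }M_J\oplus M_E .
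\]
It is defined on the special fiber, so it does not depend on $\lambda$. If $\cl(\gamma)\in F^2$, then $B_\gamma$ vanishes on $F_\lambda\times F_\lambda$, because $F^4H^6_{\dR}=0$.

Suppose that $\theta\cdot\pi_*\gamma\neq0$. The class $c_1(\Theta)$ lies in $F^1H^2_{\dR}(J)=F_J\wedge M_J$, and $t^*c_1(\Theta)=\pi^*c_1(\theta)$. So there is $u\in F_J$ such that $B_\gamma(u,-)$ is nonzero on $M_J$. Then $\lambda\mapsto B_\gamma(u,\omega+\lambda)$ is a nonconstant affine function, and $\cl(\gamma)\notin F^2$ outside its zero set. Since $k$ is countable, there are only countably many $\gamma$.
\end{proof}

For a coherent sheaf $\cF$ on $\fX$, the sheaves $R^i\pi_*\cF$ are coherent and vanish for $i\geq2$. We regard them as sheaves on the projective $W$-scheme $S$. Put
\[
\chi_\pi(\cF)=\rk\pi_*\cF-\rk R^1\pi_*\cF,\qquad\delta(\cF)=\pi_*\ch_2(\cF),
\]
where $\delta(\cF)$ is taken modulo numerical equivalence on $S_1$. Both invariants are additive. The relative tangent bundle of $Y\to S_1$ is trivial, so Grothendieck--Riemann--Roch gives
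\begin{equation}\label{eq:GRR}
\chi_\pi(\cF)=\pi_*\ch_1(\cF),\qquad\delta(\cF)\equiv\ch_1(\pi_*\cF)-\ch_1(R^1\pi_*\cF).
\end{equation}

\begin{lemma}\label{lem:degreezero}
For every coherent sheaf $\cF$ on $\fX$, we have $\theta\cdot\delta(\cF)=0$ and $\chi_\pi(\cF)=0$.
\end{lemma}

\begin{proof}
The first equality follows from Lemmas \ref{lem:necessary} and \ref{lem:general}. Apply it also to $\cF\otimes\pi^*\theta$. Since $\delta(\cF\otimes\pi^*\theta)=\delta(\cF)+\chi_\pi(\cF)\,\theta$, we get $\chi_\pi(\cF)\,\theta^2=0$.
\end{proof}

Let $\cQ$ be a coherent sheaf of rank zero on the regular scheme $S$. Its determinant is $\cO(\sum\ell_Z(\cQ)Z)$, where $Z$ runs through the prime divisors and $\ell_Z$ is the length at the generic point of $Z$. The prime divisor $S_1$ is principal. Hence
\begin{equation}\label{eq:det}
\ch_1(\cQ)=\sum_{Z\text{ flat over }W}\ell_Z(\cQ)\,[Z_1].
\end{equation}
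Each $Z_1$ in this sum is a nonzero effective divisor on $S_1$, so $\theta\cdot Z_1>0$.

\begin{lemma}\label{lem:vertical}
If $\cF$ is killed by a nonzero coherent ideal of $\cO_S$, then $\delta(\cF)=0$.
\end{lemma}

\begin{proof}
The ideal contains a product of ideals of integral closed subschemes $Z\neq S$. After filtering $\cF$, we may assume that it is killed by the ideal of one such $Z$. Then the sheaves $R^i\pi_*\cF$ are supported on $Z$. By \eqref{eq:GRR} and \eqref{eq:det}, $\delta(\cF)$ is zero unless $Z$ is a divisor flat over $W$, in which case it is a multiple of $Z_1$. The multiple is zero by Lemma \ref{lem:degreezero}.
\end{proof}

\subsection{The generic fiber of \texorpdfstring{$\pi$}{pi}}\label{sub:generic}

The formal scheme $\fX$ is algebraic locally over $S$, and this gives a meaning to the generic fiber of $\pi$. Let $U\subset S$ be an affine open subset meeting $S_1$. Let $R_U$ be the $p$-adic completion of $\cO(U)$. It is noetherian and flat over $\cO(U)$. It is a domain, because it is $p$-complete and $p$-torsion free and $R_U/p$ is a domain. Let $L_U$ be its fraction field. For $U'\subset U$, the map $R_U\to R_{U'}$ is flat, hence injective.

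By smoothness, the zero section of $Y$ over $U_1$ lifts to a section of $\fX$ over $\operatorname{Spf}R_U$. So this part of $\fX$ is the completion of a proper $R_U$-scheme
\[
X_U\cong E\times\Spec R_U,
\]
by an isomorphism which is the given one modulo $p$. A coherent sheaf $\cF$ on $\fX$ defines a coherent sheaf $\cF_U$ on $X_U$ with the same cohomology over $R_U$. Both $X_U$ and $\cF_U$ are compatible with restriction to $U'\subset U$. We write $\cF_{L_U}$ for the restriction of $\cF_U$ to the genus one curve $X_U\otimes L_U$. By Riemann--Roch and Lemma \ref{lem:degreezero},
\begin{equation}\label{eq:deg}
\deg\cF_{L_U}=\chi(\cF_{L_U})=\chi_\pi(\cF)=0
\end{equation}
for every coherent sheaf $\cF$ on $\fX$.

\begin{lemma}\label{lem:semistable}
Every coherent sheaf $\cF$ on $\fX$ has a coherent subsheaf $\cF^+$, killed by a nonzero coherent ideal of $\cO_S$, such that $\cG=\cF/\cF^+$ has the following properties. For every $U$, the sheaf $\cG_U$ has no $R_U$-torsion, and $\cG_{L_U}$ is a semistable vector bundle of degree zero, possibly of rank zero.
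\end{lemma}

\begin{proof}
Let $\cF_{L_U}^+\subset\cF_{L_U}$ be the step of the Harder--Narasimhan filtration made of the torsion and of the positive slopes. Its formation commutes with field extensions \cite[Theorem 1.3.7]{HuL10}. Let $\cF_U^+\subset\cF_U$ be its preimage. This is the unique coherent subsheaf with generic fiber $\cF^+_{L_U}$ such that $\cG_U=\cF_U/\cF_U^+$ has no $R_U$-torsion.

Let $U'\subset U$. By flatness, $\cG_U\otimes R_{U'}$ embeds in
\[
\cG_{L_U}\otimes_{L_U}(L_U\otimes_{R_U}R_{U'}).
\]
On affine open subsets this is a free module over $L_U\otimes_{R_U}R_{U'}$, which is a localization of the domain $R_{U'}$. So $\cG_U\otimes R_{U'}$ has no $R_{U'}$-torsion, and $\cF_U^+\otimes R_{U'}=\cF^+_{U'}$. Hence the completions of the $\cF^+_U$ glue to a coherent subsheaf $\cF^+\subset\cF$.

Now apply \eqref{eq:deg} to $\cF^+$. The sheaf $\cF^+_{L_U}$ has positive degree unless it is zero, so it is zero. Therefore the kernel of $\cO_{\widehat S}\to\pi_*\mathcal{E}nd(\cF^+)$ is a nonzero coherent ideal, and it comes from $S$. Finally, $\cG_{L_U}$ is a vector bundle of degree zero with no positive slope. So it is semistable.
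\end{proof}

\subsection{Twisting by torsion line bundles}

Let $\ell\neq p$ be a prime, and choose a nontrivial $\mu_\ell$-torsor on $E$ over $W$. Its pullback to $Y$ lifts uniquely to $\fX$. Let $\cN_\ell$ be the associated line bundle. It is numerically trivial on $Y$. By uniqueness, the torsor on $X_U$ is pulled back from $E$. So $\cN_\ell$ has exact order $\ell$ on the geometric generic fiber of $X_U$.

\begin{proposition}\label{prop:delta}
Let $\cF$ be a coherent sheaf on $\fX$, and let $\cG$ be as in Lemma \ref{lem:semistable}. For $\ell$ large, $\pi_*(\cG\otimes\cN_\ell)=0$, and $\cQ=R^1\pi_*(\cG\otimes\cN_\ell)$ vanishes at all points of codimension $\leq1$ of $S\otimes K$. Moreover $\delta(\cF)=0$.
\end{proposition}

\begin{proof}
Fix $U$. On the geometric generic fiber of $X_U$, a line bundle of degree zero with a nonzero map to $\cG$ is one of the Jordan--H\"older factors of $\cG$. There are finitely many of these. So for $\ell$ large, $\cG\otimes\cN_\ell$ has no $H^0$ on this curve, and by \eqref{eq:deg} no $H^1$ either. Thus $\pi_*(\cG\otimes\cN_\ell)$ and $\cQ$ have rank zero. The first sheaf is torsion free by Lemma \ref{lem:semistable}, so it vanishes. By \eqref{eq:GRR} and \eqref{eq:det},
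\[
\delta(\cG)=\delta(\cG\otimes\cN_\ell)\equiv-\sum_{Z\text{ flat over }W}\ell_Z(\cQ)\,[Z_1].
\]
The left side has degree zero with respect to $\theta$, by Lemma \ref{lem:degreezero}. Hence all the lengths $\ell_Z(\cQ)$ in the sum vanish, and $\delta(\cG)=0$. By Lemma \ref{lem:vertical}, we also have $\delta(\cF^+)=0$.
\end{proof}

\begin{theorem}\label{thm:threefold}
For very general $\lambda$, the formal scheme $\fX$ of Construction \ref{cons:X} has properties (i), (ii), and (iii) of Theorem \ref{thm:threefold-intro}.
\end{theorem}

\begin{proof}
Property (i) is Corollary \ref{cor:hodge}, and (ii) is Proposition \ref{prop:lifts}. By Proposition \ref{prop:delta}, $\pi_*\ch_2(\xi)\equiv0$ for every $\xi\in K_0(\fX)_\QQ$. On the other hand, $\pi_*z=D\not\equiv0$. This proves (iii).
\end{proof}

\section{Formal abelian schemes of Weil type}\label{sec:weil}

\subsection{The Hodge classes}

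Choose an elliptic curve over $\mathbb F_p$ whose Frobenius has trace $1$. It is ordinary. In this section, $E$ denotes its canonical lift to $\ZZ_p$. The Frobenius lifts to an endomorphism $\tau$ of $E$ with $\tau^2-\tau+p=0$, and $\sigma=2\tau-1$ satisfies $\sigma^2=1-4p$.

The two eigenvalues of $\tau$ on $H^1_{\dR}(E)$ are distinct modulo $p$. So there is a basis $\omega,\eta$ of eigenvectors, with $\omega$ spanning $F^1$ and with $\omega\eta$ the class of a point. We have $\sigma^*\omega=-\rho\,\omega$ and $\sigma^*\eta=\rho\,\eta$, where $\rho^2=1-4p$.

Let $A=E^4$, and let $\omega_i,\eta_i$ be the classes coming from the $i$-th factor. We write $H^1_{\dR}(A)=M_+\oplus M_-$, with
\[
M_+=\langle\omega_1,\omega_2,\eta_3,\eta_4\rangle,\qquad M_-=\langle\omega_3,\omega_4,\eta_1,\eta_2\rangle .
\]
These are the eigenspaces of $(\sigma,\sigma,-\sigma,-\sigma)$. The classes
\[
w_+=\omega_1\eta_3\omega_2\eta_4,\qquad w_-=\omega_3\eta_1\omega_4\eta_2
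\]
generate $\bigwedge^4M_+$ and $\bigwedge^4M_-$.

Let $P$ be the divisor $\{x+y=0\}-(0\times E)-(E\times0)$ on $E\times E$, and let $P'=(1\times\sigma)^*P$. Their pullbacks along the projection to the factors $i$ and $j$ have the classes
\[
\cl(P_{ij})=\omega_i\eta_j+\omega_j\eta_i,\qquad\cl(P'_{ij})=\rho\,(\omega_i\eta_j-\omega_j\eta_i).
\]
Hence the cycle $z=(1-4p)P_{13}P_{24}+P'_{13}P'_{24}$ on $A_1$ satisfies
\begin{equation}\label{eq:weil}
\cl(z)=2(1-4p)(w_++w_-),\qquad\deg z^2\neq0 .
\end{equation}
The product polarization $H$ has class $\sum\omega_i\eta_i\in M_+\wedge M_-$. So $\cl(H)\cup w_\pm=0$.

Let $\lambda\in p^2\ZZ_p^8$ be a pair of linear maps
\[
\langle\omega_1,\omega_2\rangle\to p^2\langle\eta_3,\eta_4\rangle,\qquad\langle\omega_3,\omega_4\rangle\to p^2\langle\eta_1,\eta_2\rangle,
\]
and let $F_+\subset M_+$ and $F_-\subset M_-$ be their graphs. Let $\fA$ be the formal abelian scheme attached to $F_+\oplus F_-$ by Theorem \ref{thm:GM}. Since $F_\pm$ has rank $2$, the classes $w_\pm$ and $\cl(z)$ lie in $F^2H^4_{\dR}(\fA)$.

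\begin{lemma}\label{lem:weilgeneral}
For very general $\lambda$, every coherent sheaf $\cF$ on $\fA$ satisfies
\[
\ch_1(\cF)\equiv0,\qquad\ch_2(\cF)\cdot H^2=0 .
\]
\end{lemma}

\begin{proof}
Let $x$ be one of the countably many classes of cycles of codimension $r\in\{1,2\}$ on $A_1$. The condition $x\in F^r$ is polynomial in $\lambda$. So if it holds for a very general $\lambda$, it holds identically. The graphs form a dense open subset of a product of two Grassmannians, which is homogeneous under $G=\mathrm{GL}(M_+)\times\mathrm{GL}(M_-)$. Hence $F^r$ contains the whole $G$-representation generated by $x$.

Over $K$, the representation $\bigwedge^{2r}(M_+\oplus M_-)$ is the sum of the pairwise non-isomorphic irreducible representations $\bigwedge^aM_+\otimes\bigwedge^bM_-$ with $a+b=2r$. Such a summand lies in $F^r$ only if
\[
\max(a-2,0)+\max(b-2,0)\geq r .
\]
For $r=1$ this never happens, and for $r=2$ it forces $(a,b)=(4,0)$ or $(0,4)$. So $x=0$ if $r=1$, and $x\in Kw_++Kw_-$ if $r=2$. We conclude by Lemma \ref{lem:necessary} and the equality $\cl(H)\cup w_\pm=0$.
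\end{proof}

\subsection{Semistable reduction}

From now on $\lambda$ is very general. Slopes $\mu$ and semistability on $A_1$ are taken with respect to $H$. The next lemma is Langton's argument \cite{Lgt75}; compare \cite[\S2.B]{HuL10} and \cite{Li20}.

\begin{lemma}\label{lem:langton}
Let $\cF\neq0$ be a coherent sheaf on $\fA$ without $p$-torsion, such that $\cF/p\cF$ is torsion free. There is a coherent subsheaf $\cF'\subset\cF$, containing $p^n\cF$ for some $n$, such that $\cF'/p\cF'$ is torsion free and semistable.
\end{lemma}

\begin{proof}
Suppose not. We define subsheaves $\cF=\cF^0\supset\cF^1\supset\cdots$ inductively. Let $B^n$ be the maximal destabilizing subsheaf of $\cF^n/p\cF^n$, let $G^n$ be the quotient by $B^n$, and let $\cF^{n+1}$ be the kernel of $\cF^n\to G^n$. There is an exact sequence
\[
0\longrightarrow G^n\overset{p}{\longrightarrow}\cF^{n+1}/p\cF^{n+1}\longrightarrow B^n\longrightarrow0 .
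\]
So the middle term is again torsion free, and the construction continues. All the sheaves $\cF^n/p\cF^n$ have degree zero by Lemma \ref{lem:weilgeneral}. Thus $\mu(B^n)>0$ and $\deg G^n=-\deg B^n<0$.

Nonzero subsheaves of $G^n$ have slope $<\mu(B^n)$, and those of $B^n$ have slope $\leq\mu(B^n)$. Hence $\mu(B^{n+1})\leq\mu(B^n)$, and equality forces $B^{n+1}\cap G^n=0$. These slopes are positive with bounded denominators, so they are eventually constant. From then on, the maps $G^n\to G^{n+1}$ are injective. Their ranks are eventually constant, and then so are their degrees. At that point the $G^n$ form an increasing chain inside one reflexive hull, so they stabilize. After renumbering, we may assume that
\[
p:\cF^n/\cF^{n+1}\longrightarrow\cF^{n+1}/\cF^{n+2}
\]
is an isomorphism for all $n\geq0$.

It follows that $\cF^i=p^i\cF^0+\cF^n$ for $i\leq n$. Therefore $Q_n=\cF^0/\cF^n$ is flat over $W_n$, and $Q_{n+1}/p^nQ_{n+1}=Q_n$. The limit of the $Q_n$ is a coherent sheaf on $\fA$ without $p$-torsion, whose reduction $G^0$ has negative degree. This contradicts Lemma \ref{lem:weilgeneral}.
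\end{proof}

We need three facts about a torsion free sheaf $G$ on an abelian variety of dimension $4$ over $k$, with $c_1(G)\equiv0$.
\begin{enumerate}[(a)]
\item If $G$ is semistable, then it is strongly semistable, because the cotangent bundle is trivial \cite[Theorem 2.1]{MeR83}.
\item If $G$ is strongly semistable, then $\ch_2(G)\cdot H^2\leq0$ \cite[Theorem 3.2]{Lan04}.
\item If $G$ is strongly semistable and reflexive, and $\ch_2(G)\cdot H^2=0$, then $G$ is locally free with numerically trivial Chern classes \cite[Theorem 4.1]{Lan11}.
\end{enumerate}

\begin{theorem}\label{thm:weil}
For very general $\lambda$, every coherent sheaf $\cF$ on $\fA$ satisfies $\ch_1(\cF)\equiv0$ and $\ch_2(\cF)\equiv0$. In particular $\fA$ does not satisfy $\FM_2$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:weilgeneral}, it remains to treat $\ch_2$.

Suppose first that $\cF$ has rank zero. We may assume that it has no $p$-torsion. Then $\ch_1(\cF)$ is represented by the divisorial part of the support of $\cF/p\cF$, with positive multiplicities. By Lemma \ref{lem:weilgeneral}, this part is empty. So $\ch_2(\cF)$ is effective, and it vanishes by the same lemma.

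In general, the kernel and the cokernel of $\cF\to\cF^{\vee\vee}$ have rank zero. So we may assume that $\cF$ is reflexive and nonzero. Locally, $\cF$ is then the kernel of a map of free modules. Hence it has no $p$-torsion, and $\cF/p\cF$ embeds locally in a free module. By Lemma \ref{lem:langton}, we can modify $\cF$ without changing $\spc\cF$ so that $G=\cF/p\cF$ is torsion free and semistable.

The reflexive hull $G^{\vee\vee}$ is semistable as well. Let $Z$ be the effective cycle of codimension $2$ attached to $G^{\vee\vee}/G$, so that $\ch_2(G^{\vee\vee})=\ch_2(G)+Z$. By (a), (b), and Lemma \ref{lem:weilgeneral},
\[
0\geq\ch_2(G^{\vee\vee})\cdot H^2=Z\cdot H^2\geq0 .
\]
So $Z=0$, and (c) gives $\ch_2(G)=\ch_2(G^{\vee\vee})\equiv0$. The last assertion follows from \eqref{eq:weil}.
\end{proof}

\section{Consequences in all dimensions and in rigid geometry}\label{sec:consequences}

In this section $\fX$ is the threefold of Theorem \ref{thm:threefold}, and $z$ is the cycle \eqref{eq:z}.

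\subsection{All dimensions and codimensions}

\begin{theorem}\label{thm:all}
Let $2\leq r\leq d-1$, let $\fX'=\fX\times\widehat{\mathbb P}^{d-3}$, and let $h$ be the hyperplane class. The cycle $z'=z\times h^{r-2}$ satisfies $\cl(z')\in F^r$. If $V$ is a discrete valuation ring finite over $\ZZ_p$ or over $W$, there is no $\xi\in K_0(\fX'_V)_\QQ$ with $\ch_r(\xi)\equiv z'$.
\end{theorem}

\begin{proof}
The first assertion follows from Corollary \ref{cor:hodge}. For the second, we may take $V=W$ by Lemma \ref{lem:ramified}. Put $m=d-3$, and let $q:\fX'\to\fX$ be the projection. For $\xi\in K_0(\fX')_\QQ$, write
\[
\ch(\xi)=\sum_{i=0}^m\alpha_i\times h^i,\qquad\alpha_i\in\CH^*(Y)_\QQ .
\]
By Grothendieck--Riemann--Roch,
\[
\ch\big(Rq_*\xi(n)\big)=\sum_{i=0}^m\alpha_i\int_{\mathbb P^m}h^ie^{nh}\operatorname{td}(\mathbb P^m).
\]
The matrix of these integrals, for $0\leq i,n\leq m$, is invertible. So each $\alpha_i$ is the Chern character of an element of $K_0(\fX)_\QQ$. If $\ch_r(\xi)\equiv z'$, then the codimension $2$ component of $\alpha_{r-2}$ is numerically equivalent to $z$. This contradicts Theorem \ref{thm:threefold}.
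\end{proof}

\subsection{Failure of the resolution property}

Let $\fX_K$ be the rigid generic fiber of $\fX$. Every coherent sheaf on $\fX_K$ is the generic fiber $\cF_K$ of a coherent sheaf $\cF$ on $\fX$ without $p$-torsion \cite{BoL93}. Since $R\Gamma(\fX,\cF)$ is a perfect complex of $W$-modules, we have $\chi(\fX_K,\cF_K)=\chi(Y,\spc\cF)$.

\begin{theorem}\label{thm:resolution}
Every vector bundle on $\fX_K$ has Euler characteristic $0$. The structure sheaf of a point of $\fX_K$ has no finite resolution by vector bundles, and some coherent sheaf on $\fX_K$ is not a quotient of a vector bundle.
\end{theorem}

\begin{proof}
Let $\cF$ be a model without $p$-torsion of a vector bundle of rank $e$. The Fitting ideal $\operatorname{Fitt}_{e-1}(\cF)$ is zero, and $\operatorname{Fitt}_e(\cF)$ contains a power of $p$. The same then holds for the sheaves $\cF_U$ of \S\ref{sub:generic}. So $\cF_U[1/p]$ is locally free. In particular $\cF_U$ has no $R_U$-torsion, and $\cG=\cF$ in Lemma \ref{lem:semistable}.

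Let $\cN_\ell$ and $\cQ$ be as in Proposition \ref{prop:delta}. Over $R_U[1/p]$, the cohomology of $\cF_U\otimes\cN_\ell$ is computed by a map between two finite projective modules. They have the same rank by \eqref{eq:deg}. So the support of $\cQ\otimes R_U[1/p]$ is the zero locus of a determinant. If this locus is not empty, it contains a point of codimension $\leq1$. As $\Spec R_U\to S$ is flat, such a point lies over a point of codimension $\leq1$ of $S\otimes K$. But $\cQ$ vanishes there. Hence $\cQ$ is killed by a power of $p$, and $\spc\cQ=0$. Since $\cN_\ell$ is numerically trivial on $Y$, we obtain
\[
\chi(\fX_K,\cF_K)=\chi\big(Y,\spc(\cF\otimes\cN_\ell)\big)=-\chi(S_1,\spc\cQ)=0 .
\]

The structure sheaf of a point has positive Euler characteristic, so it has no finite resolution by vector bundles. If every coherent sheaf were a quotient of a vector bundle, such a resolution would exist, because the local rings of $\fX_K$ are regular of dimension $3$.
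\end{proof}

\begin{thebibliography}{AMMN22}

\bibitem[AMMN22]{AMMN22}
Antieau, Benjamin; Mathew, Akhil; Morrow, Matthew; Nikolaus, Thomas.
On the Beilinson fiber square. Duke Math. J. 171 (2022), no. 18, 3707--3806.

\bibitem[BaL87]{BaL87}
B\u{a}nic\u{a}, Constantin; Le Potier, Joseph.
Sur l'existence des fibr\'es vectoriels holomorphes sur les surfaces non-alg\'ebriques. J. Reine Angew. Math. 378 (1987), 1--31.

\bibitem[Bei14]{Bei14}
Beilinson, Alexander.
Relative continuous $K$-theory and cyclic homology. M\"unster J. Math. 7 (2014), no. 1, 51--81.

\bibitem[BeI70]{BeI70}
Berthelot, Pierre; Illusie, Luc.
Classes de Chern en cohomologie cristalline. C. R. Acad. Sci. Paris S\'er. A-B 270 (1970), A1695--A1697 and A1750--A1752.

\bibitem[BeO83]{BeO83}
Berthelot, Pierre; Ogus, Arthur.
$F$-isocrystals and de Rham cohomology. I. Invent. Math. 72 (1983), no. 2, 159--199.

\bibitem[BEK14]{BEK14}
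Bloch, Spencer; Esnault, H\'el\`ene; Kerz, Moritz.
$p$-adic deformation of algebraic cycle classes. Invent. Math. 195 (2014), no. 3, 673--722.

\bibitem[BEK14b]{BEK14b}
Bloch, Spencer; Esnault, H\'el\`ene; Kerz, Moritz.
Deformation of algebraic cycle classes in characteristic zero. Algebr. Geom. 1 (2014), no. 3, 290--310.

\bibitem[BoL93]{BoL93}
Bosch, Siegfried; L\"utkebohmert, Werner.
Formal and rigid geometry. I. Rigid spaces. Math. Ann. 295 (1993), no. 2, 291--317.

\bibitem[EGA III]{EGA3}
Grothendieck, Alexander.
\'El\'ements de g\'eom\'etrie alg\'ebrique. III, premi\`ere partie. Inst. Hautes \'Etudes Sci. Publ. Math. No. 11 (1961).

\bibitem[FMW99]{FMW99}
Friedman, Robert; Morgan, John W.; Witten, Edward.
Vector bundles over elliptic fibrations. J. Algebraic Geom. 8 (1999), no. 2, 279--401.

\bibitem[GiM87]{GiM87}
Gillet, Henri; Messing, William.
Cycle classes and Riemann--Roch for crystalline cohomology. Duke Math. J. 55 (1987), no. 3, 501--538.

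\bibitem[GiS99]{GiS99}
Gillet, Henri; Soul\'e, Christophe.
Filtrations on higher algebraic $K$-theory. Algebraic $K$-theory (Seattle, WA, 1997), 89--148, Proc. Sympos. Pure Math., 67, Amer. Math. Soc., 1999.

\bibitem[Gra78]{Gra78}
Grayson, Daniel R.
Products in $K$-theory and intersecting algebraic cycles. Invent. Math. 47 (1978), no. 1, 71--83.

\bibitem[Hu25]{Hu25}
Hu, Xiaowen.
On the algebraic $K$-theory of smooth schemes over truncated Witt vectors. arXiv:2507.12458 (2025).

\bibitem[HuL10]{HuL10}
Huybrechts, Daniel; Lehn, Manfred.
The geometry of moduli spaces of sheaves. Second edition. Cambridge University Press, 2010.

\bibitem[Kur98]{Kur98}
Kurihara, Masato.
The exponential homomorphisms for the Milnor $K$-groups and an explicit reciprocity law. J. Reine Angew. Math. 498 (1998), 201--221.

\bibitem[Lan04]{Lan04}
Langer, Adrian.
Semistable sheaves in positive characteristic. Ann. of Math. (2) 159 (2004), no. 1, 251--276.

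\bibitem[Lan11]{Lan11}
Langer, Adrian.
On the S-fundamental group scheme. Ann. Inst. Fourier 61 (2011), no. 5, 2077--2119.

\bibitem[Lgt75]{Lgt75}
Langton, Stacy G.
Valuative criteria for families of vector bundles on algebraic varieties. Ann. of Math. (2) 101 (1975), 88--110.

\bibitem[Li20]{Li20}
Li, Shizhang.
On rigid varieties with projective reduction. J. Algebraic Geom. 29 (2020), no. 4, 669--690.

\bibitem[MeR83]{MeR83}
Mehta, V. B.; Ramanathan, A.
Homogeneous bundles in characteristic $p$. Algebraic geometry---open problems (Ravello, 1982), 315--320, Lecture Notes in Math., 997, Springer, 1983.

\bibitem[Mes72]{Mes72}
Messing, William.
The crystals associated to Barsotti--Tate groups: with applications to abelian schemes. Lecture Notes in Math., 264, Springer, 1972.

\bibitem[Mor19]{Mor19}
Morrow, Matthew.
A variational Tate conjecture in crystalline cohomology. J. Eur. Math. Soc. 21 (2019), no. 11, 3467--3511.

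\bibitem[Pet21]{Pet21}
Petrov, Alexander.
Rigid-analytic varieties with projective reduction violating Hodge symmetry. Compos. Math. 157 (2021), no. 3, 625--640.

\bibitem[ThT90]{ThT90}
Thomason, R. W.; Trobaugh, Thomas.
Higher algebraic $K$-theory of schemes and of derived categories. The Grothendieck Festschrift, Vol. III, 247--435, Progr. Math., 88, Birkh\"auser, 1990.

\bibitem[Voi02]{Voi02}
Voisin, Claire.
A counterexample to the Hodge conjecture extended to K\"ahler varieties. Int. Math. Res. Not. 2002, no. 20, 1057--1075.

\end{thebibliography}
\end{document}
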